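\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,microtype,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{globtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\zo}{\{0,1\}}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathbf X}
\newcommand{\Y}{\mathbf Y}
\newcommand{\W}{\mathbf W}
\newcommand{\U}{\mathbf U}
\newcommand{\minH}{\mathbf H_\infty}
\newcommand{\sfE}{\mathsf E}
\newcommand{\HNP}{\mathsf H_{\mathrm{NP}}}
\newcommand{\HAM}{\mathsf H_{\mathrm{AM}}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\SExt}{\mathsf{SExt}}
\newcommand{\Amp}{\mathsf{Amp}}
\newcommand{\Hash}{\mathsf{Hash}}
\newcommand{\Samp}{\mathsf{Samp}}
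\newcommand{\Post}{\mathsf{Post}}
\newcommand{\Reduce}{\mathsf{Reduce}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\Test}{Test}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator*{\E}{\mathbb E}

\title{Extractors for Samplable Distributions with Negligible Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Trevisan and Vadhan [TV, FOCS'00] showed that worst-case hardness assumptions yield seedless extractors for distributions sampled by circuits of size $n^c$. Their extractor and its successors achieve at best inverse-polynomial error, whereas cryptographic keys call for negligible error. Applebaum, Artemenko, Shaltiel and Yang [AASY, Comp.\ Complexity'16] proved that black-box reductions cannot achieve negligible error, even with access to any fixed level of the polynomial hierarchy.

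We construct polynomial-time extractors with \emph{negligible} error. For every constant $\alpha>0$, we extract $k-n^\alpha$ bits from any samplable distribution of min-entropy $k$. The assumption is that some problem in $\sfE$ has no constant-round Arthur--Merlin protocols of size $2^{\beta n}$. This is the standard hardness assumption against nondeterministic circuits, strengthened by requiring that $\beta>0$ not depend on the number of rounds. The same assumption gives negligible error for multiplicative extractors, for incompressible Boolean functions, and for pseudorandom generators with any seed length $\omega(\log n)$.

Our reduction is not black-box. It rests on an unconditional result, a \emph{high-precision Goldwasser--Sipser protocol}: for every constant $d$, a lower bound on the number of inputs accepted by a size-$s$ circuit can be verified up to relative error $s^{-d}$ in a constant number of rounds and in time $s^{C}$, where $C$ does not depend on $d$. We combine this protocol with the recent multiplicative extractor of Ball, Chattopadhyay, Gurumukhani, Shaltiel and Zhao.
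\end{abstract}

\clearpage
\tableofcontents
\clearpage

\section{Introduction}

\subsection{Background}

A physical source of randomness is rarely uniform, and a cryptographic key has to be. Seedless extractors bridge this gap for sources from a restricted class. To preserve standard notions of security, the extracted key should be at \emph{negligible} distance from uniform, that is, at distance $n^{-\omega(1)}$.

\begin{definition}[Seedless extractors]
Let $\cC$ be a class of distributions on $\zo^n$ and let $\Ext:\zo^n\to\zo^m$. We call $\Ext$ a \emph{$(k,\eps)$-extractor} for $\cC$ if $\Ext(\X)$ is $\eps$-close to uniform whenever $\X\in\cC$ and $\minH(\X)\ge k$. We call it \emph{$(k,\eps)$-multiplicative} if all such $\X$ satisfy $\Pr[\Ext(\X)=\sigma]\le e^{\eps}2^{-m}$ for every $\sigma$.
\end{definition}

Trevisan and Vadhan \cite{TV00} proposed the class of all sources that small circuits can generate. Ball, Goldin, Dachman-Soled and Mutreja \cite{BDGM23} enlarged it by allowing conditioning on an efficiently recognizable event.

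\begin{definition}[Samplable distributions with postselection]
The class $\cC_s$ consists of the distributions $(\Samp(\mathbf R)\mid\Post(\mathbf R)=1)$, where $\mathbf R$ is a uniform string and $\Samp,\Post$ are deterministic circuits of total size at most $s$.
\end{definition}

The goal is an extractor for $\cC_{n^c}$ whose running time is a larger polynomial. Such extractors imply circuit lower bounds, so all constructions are conditional.

\paragraph{Hardness assumptions.}
The standard assumption in this area, which we denote $\HNP$, says that some $f\in\sfE=\mathsf{DTIME}(2^{O(n)})$ requires nondeterministic circuits of size $2^{\beta\ell}$ on all large input lengths $\ell$, for a constant $\beta>0$. Stronger variants use $\Sigma_i$-circuits, which have gates for the $i$-th level of the polynomial hierarchy.

\paragraph{Previous work on extractors for samplable distributions.}
The extractor of \cite{TV00} needs entropy rate close to one and hardness against $\Sigma_6$-circuits, and it has error $n^{-c}$. The first two features have since been improved considerably.
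\begin{description}
\item[The assumption:] For the same parameters, $\HNP$ suffices \cite{BDGM23,Sha25a}.
\item[The min-entropy:] The threshold was lowered to $n^\alpha$ under assumptions against $\Sigma_i$-circuits \cite{BSS25,Sha25b}. Oh and Shaltiel \cite{OS26} reached $O(\log n)$, for one bit and constant error, under an incomparable assumption. Ball, Chattopadhyay, Gurumukhani, Shaltiel and Zhao \cite{BCGSZ26} recently obtained both results from $\HNP$, and handled polylogarithmic entropy under hardness against $\Sigma_2$-circuits.
\item[The error:] None of these works achieves negligible error, even for one output bit and min-entropy $n-1$. To reach error $n^{-d}$, they need a running time whose exponent grows with $d$.
\end{description}

\paragraph{The barrier to negligible error.}
Applebaum, Artemenko, Shaltiel and Yang \cite{AASY16} showed that no black-box $\Sigma_i$-reduction, for any fixed $i$, derives negligible error from worst-case hardness. Their result covers extractors, Nisan--Wigderson generators, incompressible Boolean functions, and Boolean functions that are hard on average. It led to the study of multiplicative extractors \cite{AASY16,Sha25a} and multiplicative generators \cite{AIKS16,DS26}. A multiplicative extractor with error $n^{-c}$ preserves the security of unpredictability games such as forgery. It need not preserve indistinguishability: a one-time pad with such a key may leak a bit of the message with advantage $\Omega(n^{-c})$.

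\subsection{Our Results}

We obtain negligible error for all four objects. We assume hardness against nonuniform Arthur--Merlin protocols, where the size of a protocol is the circuit size of its verifier (Definition~\ref{def:am}).

\begin{assumption}[$\HAM$]
There are $f\in\sfE$ and $\beta>0$ such that, for every constant $r$ and all sufficiently large $\ell$, no $r$-round Arthur--Merlin protocol of size $2^{\beta\ell}$ computes $f$ on $\zo^\ell$.
\end{assumption}

Constant-round protocols can be simulated by nondeterministic circuits with a polynomial overhead that depends on $r$ \cite{BM88}. Hence $\HNP$ is \emph{equivalent} to the version of $\HAM$ in which $\beta$ may depend on $r$. The two assumptions differ only in the order of two quantifiers, and both are scaled versions of $\mathsf{EXP}\not\subseteq\mathsf{NP}/\poly$. Clearly $\HAM$ implies $\HNP$. In turn, $\HAM$ follows from a uniform assumption used in earlier work \cite{Mil01,AF09}: for some $\beta>0$, some problem in $\sfE$ requires space $2^{\beta\ell}$ on all large input lengths.\footnote{A protocol of size $S$ can be evaluated in space $\poly(S)$. If the computation tableau of a problem in $\sfE$ has a small protocol, a small-space machine can find one by trying all of them and checking local consistency. We do not use this implication.}

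\subsubsection{Extractors}

\begin{globtheorem}[extracting almost all the entropy with negligible error]\label{thm:additive}
Assume $\HAM$. For all constants $0<\alpha<1$ and $c>1$ there is a negligible function $\eps$ with the following property. For all sufficiently large $n$ and every integer $n^\alpha+1\le k\le n$, there is a $(k,\eps(n))$-extractor $\Ext:\zo^n\to\zo^{m}$ for $\cC_{n^c}$ with $m=\lfloor k-n^\alpha\rfloor$, computable in time $\poly(n)$.
\end{globtheorem}

The running time is one fixed polynomial, and the error is eventually smaller than every inverse polynomial. Thus a polynomial-time cryptosystem that is secure with a uniform key stays secure with the extracted key. Table~\ref{tab} compares Theorem~\ref{thm:additive} with earlier work. We derive it from a multiplicative version.

\begin{globtheorem}[multiplicative extractors with negligible error]\label{thm:mult}
Assume $\HAM$. For every constant $0<\alpha<1$ there is $\gamma>0$ such that, for every constant $c>1$, there is a polynomial-time $(n^\alpha,\eps)$-multiplicative extractor for $\cC_{n^c}$ with $\lfloor n^{\gamma}\rfloor$ output bits and negligible $\eps$.
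\end{globtheorem}

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.2}
\caption{Polynomial-time extractors for samplable distributions. The constants $\alpha,\gamma>0$ are arbitrary, and $\eta>0$ is small.}\label{tab}
\medskip
\begin{tabular}{|l|l|c|c|c|}
\hline
Reference & $\sfE$ is exponentially hard for & Threshold $k$ & Output & Error\\ \hline
\cite{TV00} & $\Sigma_6$-circuits & $(1-\eta)n$ & $(1-\gamma)k$ & $n^{-c}$\\
\cite{BDGM23} & nondeterministic circuits & $(1-\eta)n$ & $(1-\gamma)k$ & $n^{-c}$\\
\cite{Sha25b} & $\Sigma_{i+3}$-circuits & $n^{1/i}$ & $(1-\gamma)k$ & $n^{-c}$\\
\cite{OS26} & (an incomparable assumption) & $O(\log n)$ & $1$ & $\Theta(1)$\\
\cite{BCGSZ26} & nondeterministic circuits & $O(\log n)$ & $1$ & $\Theta(1)$\\
\cite{BCGSZ26} & nondeterministic circuits & $n^\alpha$ & $(1-\gamma)k$ & $n^{-c}$\\
\cite{BCGSZ26} & $\Sigma_2$-circuits & $\polylog(n)$ & $(1-\gamma)k$ & $n^{-c}$\\ \hline
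\textbf{Theorem~\ref{thm:additive}} & constant-round AM protocols & $n^\alpha$ & $k-k^{\gamma}$ & \boldmath$n^{-\omega(1)}$\\ \hline
\end{tabular}
\end{table}

\subsubsection{Hard Functions and Pseudorandom Generators}

\begin{globtheorem}[hardness and pseudorandomness with negligible error]\label{thm:prg}
Assume $\HAM$. Let $c>1$ and $0<\alpha<1$ be constants, and let $\lambda=\lambda(n)\le n$ be computable in time $\poly(n)$, with $\lambda=\omega(\log n)$. There are a negligible $\eps(n)$ and the following functions, each computable in time $\poly(n)$.
\begin{enumerate}[label=(\alph*)]
\item A function $\psi:\zo^\lambda\to\zo$ that agrees with every size-$n^c$ circuit on at most a $1/2+\eps$ fraction of inputs.
\item A generator $G:\zo^\lambda\to\zo^n$ that $\eps$-fools every size-$n^c$ circuit.
\item A function $\chi:\zo^n\to\zo$ such that, for uniform $\X$ and every size-$n^c$ circuit $A$ with at most $n-n^\alpha$ output bits, $(A(\X),\chi(\X))$ is $\eps$-close to $(A(\X),\U_1)$.
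\end{enumerate}
\end{globtheorem}

The seed length in (b) is optimal, because a generator with $O(\log n)$ seed bits outputs some string with inverse-polynomial probability.

\subsubsection{A High-Precision Set Lower Bound Protocol}

The protocol of Goldwasser and Sipser \cite{GS86} verifies a lower bound on the size of a set up to relative error $\delta$, in time polynomial in $1/\delta$. We show, unconditionally, that additional rounds remove this dependence for every inverse-polynomial $\delta$.

\begin{globtheorem}[high-precision Goldwasser--Sipser]\label{thm:gs}
There is an absolute constant $C$ such that, for every integer $d\ge1$, there is a constant-round Arthur--Merlin protocol with the following guarantee for all sufficiently large $s$. The input is $1^s$, a circuit $A$ of size at most $s$, and a ratio $\theta$ of two integers in $[1,2^s]$. The verifier runs in time $s^C$, and:
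\begin{itemize}
\item if $|A^{-1}(1)|\ge(1+s^{-d})\theta$, some prover is accepted with probability at least $2/3$;
\item if $|A^{-1}(1)|\le\theta$, every prover is accepted with probability at most $1/3$.
\end{itemize}
\end{globtheorem}

Any such protocol must use the code of $A$. A verifier that only evaluates $A$ at $o(s^d)$ points is unlikely to notice the removal of a random $O(s^{-d})$ fraction of $A^{-1}(1)$, whatever the number of rounds.

Our results are consistent with \cite{AASY16}. The reduction uses the code of the sampler, and it is really a family of reductions, one for each error $n^{-d}$. They share one size bound, and their number of rounds grows with $d$.

\paragraph{What remains open.}
We do not know whether $\HNP$ implies $\HAM$. Our error is $n^{-\omega(1)}$ with no explicit rate. Unlike \cite{BCGSZ26}, we do not handle nondeterministic postselection or polylogarithmic entropy.

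\section{Overview of the Techniques}

This section is informal, and the later proofs do not depend on it.

\subsection{Proof Overview for the Extractors}

We use the template of \cite{TV00}. Let $\widehat f:\F_q^D\to\F_q$ be the low-degree extension of the hard function. We compute a point $\W\in\F_q^D$ from the source $\X$, and then hash $\X$ with the key $\widehat f(\W)$. We take $\W$ from the multiplicative extractor of \cite{BCGSZ26}. Its error is not negligible, but we only need an upper bound on the probability of each point.

Suppose that an output $\sigma$ is too likely by a factor of $1+\eps$. To compute $\widehat f(z)$, Arthur passes a curve $\Gamma$ through $z$ and asks Merlin for the polynomial $p=\widehat f\circ\Gamma$. As in the averaging test of \cite[Section~7.2]{BCGSZ26}, which simplifies that of \cite{BDGM23}, he considers the number of pairs $(t,\text{sample})$ with $\W=\Gamma(t)$ and $\Hash_{p(t)}(\X)=\sigma$. For the correct $p$, this number exceeds a known baseline by a factor of about $1+\eps$. Outside a short list of polynomials, it exceeds the baseline only negligibly.

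If $q$ is superpolynomial, all the statistical errors in this argument are negligible. The only step whose cost depends on $\eps$ is a single set lower bound. An oracle for exact counting would make this step free, at the price of a much stronger assumption. Theorem~\ref{thm:gs} performs it within a constant-round protocol.

\subsection{Proof Overview for the Protocol}

\paragraph{Powering and hashing.}
Suppose that we must distinguish $|S|\le N$ from $|S|\ge(1+\delta)N$. The classical approach passes to the Cartesian power $S^{1/\delta}$, whose elements are too long for us. We instead take only the $s$-th power. We then keep an $N^{-(s-1)}$ fraction of the tuples using one hash function, and give the survivors short names using a second one. The result is a set of short strings of size about $N(|S|/N)^s$. After $d+1$ such steps, a gap of $1+s^{-d}$ becomes exponential.

A witness for membership in the final set is a tree with $s^{d+1}$ leaves, which Arthur cannot read. We do not know how to verify so many general $\mathsf{NP}$ statements in a constant number of rounds. However, if $|S|\le N$ then all the sets stay small, so the names do not collide and \emph{every name has at most one tree below it}. The upper bound on $|S|$ holds exactly in the soundness case, and only soundness needs uniqueness.

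\paragraph{Verifying the tree.}
Uniqueness lets us use batch verification, developed by Reingold, Rothblum and Rothblum \cite{RRR16,RRR18}; see also \cite{BGHK25}. We follow the recursion of Chen, Hong, Kalai and Xi \cite{CHKX26}. Merlin sends a checksum of the witnesses for a batch of nodes, and the parties recurse on their children. If the checksum fits a table close to the true one, Merlin is committed to that table. So a cheating Merlin must lie about many entries, and Arthur can recurse on a small random part of the batch.

The protocol of \cite{CHKX26} is for deterministic computations, and its proofs of proximity \cite{RVW13} take a super-constant number of rounds. We give a self-contained constant-round version for trees. We arrange the batch as a box of constant dimension and use a tensor-product checksum. The proof of proximity then consists of one message and a consistency check along each axis.

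\subsection{Organization}
Section~\ref{sec:prelim} collects the tools we cite. Part~\ref{part:protocol} proves Theorem~\ref{thm:gs}. Part~\ref{part:ext} uses it as a black box to prove Theorems~\ref{thm:additive}--\ref{thm:prg}.

\section{AI Use Statement}
The results and text of this paper were produced by an AI system.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
All logarithms are binary. We write $\U_m$ for an independent uniform $m$-bit string and $\minH(\X)=-\log\max_x\Pr[\X=x]$. Closeness refers to statistical distance. Conditioning on an event of probability $p$ lowers min-entropy by at most $\log(1/p)$. Circuits have fan-in two, and their size counts inputs, outputs and gates. The field $\F_{2^\kappa}$ can be constructed deterministically in time $\poly(\kappa)$ \cite{Sho90}, and we identify it with $\zo^\kappa$.

\subsection{Interactive Protocols}

\begin{definition}[Arthur--Merlin protocols]\label{def:am}
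In each round, Arthur sends a uniformly random string and Merlin replies. Either message may be empty. At the end a deterministic \emph{verifier} reads the input and transcript, and accepts or rejects. The protocol has \emph{size} $S$ if the verifier is a circuit of size at most $S$. It \emph{computes} $f$ if the best prover is accepted with probability at least $2/3$ when $f(z)=1$, and at most $1/3$ when $f(z)=0$.
\end{definition}

\begin{lemma}[Sum-check \cite{LFKN92}]\label{lem:sumcheck}
Let $P:\F^a\to\F$ have degree at most $h$ in each variable, and let $I=I_1\times\dots\times I_a\subseteq\F^a$. There is a public-coin protocol with $O(a)$ rounds, in which Arthur has no access to $P$, runs in time $\poly(a,h,\max_b|I_b|,\log|\F|)$, and either rejects or outputs $\rho\in\F^a$ and $v\in\F$. If $\sum_{i\in I}P(i)=0$, the honest prover ensures $P(\rho)=v$. Otherwise, for every prover, Arthur outputs a pair with $P(\rho)=v$ with probability at most $ah/|\F|$.
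\end{lemma}

\subsection{Extractors}

\begin{theorem}[{\cite[Theorem~4 and Part~I]{BCGSZ26}}]\label{thm:source}
Assume $\HNP$. For every $0<\alpha<1$ there is $0<\alpha'\le\alpha$ such that, for every $c>1$ and all sufficiently large $n$, there is a polynomial-time $(n^\alpha,1/n)$-multiplicative extractor for $\cC_{n^c}$ with $\lfloor n^{\alpha'}\rfloor$ output bits.
\end{theorem}

\begin{theorem}[\cite{RRV02}]\label{thm:rrv}
For $k\le n$, $\eta>0$ and $m\le k-2\log(1/\eta)-O(1)$, there is a function $\SExt:\zo^n\times\zo^t\to\zo^m$ with $t=\polylog(n/\eta)$, computable in time $\poly(n,t)$, such that $\SExt(\X,\U_t)$ is $\eta$-close to $\U_m$ whenever $\minH(\X)\ge k$.
\end{theorem}

\subsection{List Recovery}

We use the following standard form of the Johnson bound.

\begin{lemma}\label{lem:johnson}
Let $T\subseteq\F_q$, and for each $t\in T$ let $B_t\subseteq\F_q$ have size at most $K$. If $|T|\xi^2\ge2hK$, then at most $2K/\xi^2$ polynomials $p$ of degree at most $h$ satisfy $p(t)\in B_t$ for at least $\xi|T|$ values $t\in T$.
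\end{lemma}
\begin{proof}
Suppose there are $N\ge1$ of them, and let $N_{t,a}$ count those with $p(t)=a$. Then $\sum_{t\in T}\sum_aN_{t,a}^2\le N|T|+N^2h$. Cauchy--Schwarz over the pairs with $a\in B_t$ gives $(N\xi|T|)^2\le K|T|(N|T|+N^2h)$. Hence $N\xi^2\le K+N\xi^2/2$.
\end{proof}

\part{The Protocol}\label{part:protocol}

\section{Verifying unambiguous trees in constantly many rounds}\label{sec:tree}

\begin{definition}[Tree system]\label{def:tree}
A \emph{tree system} of size $s$ and depth $d\ge1$ consists of circuits $R_0:\zo^\nu\to\zo$ and $R_1,\dots,R_d:(\zo^\nu)^{\Delta+1}\to\zo$, each of size at most $s$. It defines $S_0=R_0^{-1}(1)$ and
\[
S_j=\{x:\ R_j(x,y_1,\dots,y_\Delta)=1\text{ for some }(y_1,\dots,y_\Delta)\in S_{j-1}^\Delta\}.
\]
It is \emph{unambiguous} if this tuple is unique for every $j\ge1$ and $x\in S_j$.
\end{definition}

\begin{theorem}\label{thm:tree}
There is an absolute constant $C_1$ such that, for every $d$, there is a constant-round Arthur--Merlin protocol with the following guarantee for all sufficiently large $s$. On input a tree system of size $s$ and depth $d$ and a string $x$, the verifier runs in time $s^{C_1}$. If $x\in S_d$, some prover is always accepted. If $x\notin S_d$ and the system is unambiguous, every prover is accepted with probability at most $1/10$.
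\end{theorem}

\subsection{Construction}

\subsubsection{Components}

\begin{itemize}[leftmargin=*]
\item \textbf{Parameters.} Let $\F$ have characteristic two and size in $[s^2,2s^2)$. Identify $[\Delta]=\{1,\dots,\Delta\}$ with a subset of $\F$, noting that $\Delta\le s$. Let $g$ be the least power of two with $g\ge2s^{1/(2d)}$. Then $g^{2d}\le16^ds$.

\item \textbf{Witnesses.} For $x\in S_j$, the string $w_j(x)\in\zo^s\subseteq\F^s$ begins with the lexicographically first tuple $(y_1,\dots,y_\Delta)$ from Definition~\ref{def:tree}. We call these blocks the \emph{children}; there are none when $j=0$. They are followed by the values of all gates of $R_j$, and then by zeros. For $x\in\F^\nu\setminus S_j$, put $w_j(x)=0$.

The \emph{local equations} for $(x,w)\in\F^\nu\times\F^s$ say that all coordinates are Boolean, each gate value is correct, the output is $1$, and the padding is zero. There are $O(s)$ of them, each of degree at most two. An unambiguous system has the following property.
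\begin{itemize}
\item[$(*)$] If $(x,w)$ satisfies the local equations and all children in $w$ lie in $S_{j-1}$, then $x\in S_j$ and $w=w_j(x)$.
\end{itemize}

\item \textbf{Tables and claims.} A \emph{box} of dimension $a$ is a set $I=I_1\times\dots\times I_a$ with sides $I_b\subseteq[\Delta]$. For $a=0$ it is a single point. A \emph{table} $Z$ assigns a vector over $\F$ to each point of $I$. For $u=(u_1,\dots,u_a)$ with $u_b\in\F^{I_b}$, define
\[
\ip uZ=\sum_{i\in I}u_1(i_1)\cdots u_a(i_a)\,Z(i).
\]
A \emph{claim} is a pair $(u,v)$, and it is \emph{true of} $Z$ if $\ip uZ=v$. A claim about a sub-box becomes a claim about $I$ by padding the vectors $u_b$ with zeros. We write $u_{-b}$ for $u$ without its $b$-th vector, and $(u_{-b},\mathbf 1_\alpha)$ for $u$ with that vector replaced by the indicator of $\alpha\in I_b$.

Let $\widehat Z$ be the polynomial that interpolates $Z$ and has degree less than $|I_b|$ in variable $b$. By the Lagrange formula, a statement $\widehat Z(\rho)=v$ is a claim.
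\end{itemize}

\subsubsection{Operation}

We define a recursive procedure $\Reduce(j,I,\gamma)$, where $I$ has dimension $a=d-j$. It concerns a table $X:I\to\F^\nu$ and its \emph{witness table} $W(i)=w_j(X(i))$. Arthur has access to neither. The argument $\gamma$ is a claim about $W$, or the symbol $\bot$, which counts as true. The procedure rejects or outputs a list of claims about $X$. We describe the honest messages. Arthur rejects whenever a check fails.

\begin{enumerate}[leftmargin=*]
\item \textbf{Commit.} Let $V_b\subseteq\F^{I_b}$ consist of the vectors $(\alpha^t)_{\alpha\in I_b}$ for $0\le t<2g^2$. Merlin sends the \emph{checksum}: the values $\ip uW$ for all $u\in V_1\times\dots\times V_a$.

\item \textbf{Check the local equations.} Arthur picks uniform $\eta_b\in\F^{I_b}$ for each $b$, and a uniform linear combination $Q$ of the polynomials in the local equations. The parties run sum-check over $I$ for
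\[
P(z)=\widehat\eta_1(z_1)\cdots\widehat\eta_a(z_a)\,Q\bigl(\widehat X(z),\widehat W(z)\bigr),
\]
which has individual degree at most $3\Delta$, and obtain $(\rho,v)$. Merlin sends $\widehat X(\rho)$ and $\widehat W(\rho)$, and Arthur checks that these values give $P(\rho)=v$. This leaves one claim about $X$ and one about $W$.

\item \textbf{Check the children.} If $j\ge1$, let $Y_W(i,t)$ be the $t$-th child in $W(i)$. The parties run $\Reduce(j-1,I\times[\Delta],\bot)$ on $Y_W$, and obtain claims about $Y_W$.

We call these claims, the claim about $W$ from Step~2, and $\gamma$ the \emph{pending} claims. The truth of a pending claim whose first $a$ vectors are $u$ is determined by $\ip uW$.

\item \textbf{Open.} Let $U_b$ consist of $V_b$ and the $b$-th vector of every pending claim, and let $U=U_1\times\dots\times U_a$. For all $u\in U$, $b\in[a]$ and $\alpha\in I_b$, Merlin sends
\[
M(u)=\ip uW,\qquad M_{b,\alpha}(u_{-b})=\ip{(u_{-b},\mathbf 1_\alpha)}W.
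\]
Arthur checks that $M$ agrees with the checksum and with all pending claims, and that
\begin{equation}\label{eq:axis}
M(u)=\sum_{\alpha\in I_b}u_b(\alpha)\,M_{b,\alpha}(u_{-b})\qquad\text{for all }u\in U,\ b\in[a].
\end{equation}

\item \textbf{Shrink.} The parties do the following for each $b$ with $|I_b|>g^2$, one after another. Arthur splits $I_b$ into $\lceil|I_b|/g\rceil$ groups of size at most $g$. Independently from each group he selects one element, giving each element probability at least $1/g$. Let $I'_b$ be the selected set, and let $I'$ be $I$ with $I_b$ replaced by $I'_b$.

He picks a uniform $z_b\in\F^{I'_b}$. For each $b'\ne b$ he picks a uniform $c_{b'}\in\F^{U_{b'}}$ and sets $z_{b'}=\sum_{y\in U_{b'}}c_{b'}(y)\,y$. He computes
\begin{equation}\label{eq:newclaim}
v'=\sum_{\alpha\in I'_b}\ \sum_{u_{-b}}z_b(\alpha)\Bigl(\prod_{b'\ne b}c_{b'}(u_{b'})\Bigr)M_{b,\alpha}(u_{-b}).
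\end{equation}
The parties run $\Reduce(j,I',(z,v'))$ on $X|_{I'}$.

\item \textbf{Output} the claim about $X$ from Step~2 and all claims returned in Step~5.
\end{enumerate}

The protocol for Theorem~\ref{thm:tree} runs $\Reduce(d,I,\bot)$ on the zero-dimensional table whose only entry is $x$. Arthur then checks the output claims directly.

\subsection{Analysis of the construction}

\subsubsection{Efficiency and completeness}

A call makes at most $d+1$ recursive calls. Along a chain of calls, Step~3 is used at most $d$ times. Step~5 shrinks a side by a factor of at least $g/2\ge s^{1/(2d)}$, so it is used at most $2d$ times for each of the $d$ axes. The total number of calls is therefore at most a constant $K_d$. Each call has $O(d)$ rounds of its own, so the number of rounds is constant.

Each call creates one new output claim, so $|U_b|\le2g^2+K_d+2$ and $|U|=O_d(s)$. The messages of a call thus contain $O_d(s^3)$ field elements. Arthur's time is a fixed polynomial in $s$, multiplied by a constant that depends on $d$. For large $s$ it is at most $s^{C_1}$, with $C_1$ absolute.

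Suppose that all $X(i)$ lie in $S_j$ and $\gamma$ is true of $W$. Then the local equations hold, all children lie in $S_{j-1}$, and with honest messages \eqref{eq:newclaim} equals $\ip z{W|_{I'}}$. By induction, all checks pass and all output claims are true. This does not require unambiguity.

\subsubsection{Soundness}

Fix a call and a table $X$ with witness table $W$. Say that a table is \emph{near} if it agrees with $W$ outside some box whose sides all have size at most $g^2$. For $a=0$ every table is near.

\begin{lemma}[The checksum binds]\label{lem:bind}
At most one near table agrees with a given checksum.
\end{lemma}
\begin{proof}
The difference of two near tables is supported on a box with sides $E_b$ of size at most $2g^2$. The map $\F^{E_b}\to\F^{V_b}$ that takes inner products with the vectors in $V_b$ is injective, because it is given by a Vandermonde matrix. The tensor product of these maps is therefore injective. Apply it to each coordinate of the difference.
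\end{proof}

Given Merlin's message in Step~4, let $E_b$ be the set of $\alpha\in I_b$ for which some value $M_{b,\alpha}(u_{-b})$ differs from $\ip{(u_{-b},\mathbf 1_\alpha)}W$.

\begin{lemma}[Few errors on every axis]\label{lem:open}
If \eqref{eq:axis} holds and $|E_b|\le g^2$ for all $b$, then some near table $W''$ satisfies $M(u)=\ip u{W''}$ for all $u\in U$.
\end{lemma}
\begin{proof}
For $a=0$ take $W''=M$. Otherwise, fix one of the $s$ coordinates, and view the error $M(u)-\ip uW$ in that coordinate as a tensor in $\F^{U_1}\otimes\dots\otimes\F^{U_a}$. Let $L_b\subseteq\F^{U_b}$ be spanned by the vectors $(y(\alpha))_{y\in U_b}$ for $\alpha\in E_b$. By \eqref{eq:axis}, for every $b$ the error lies in
\[
\F^{U_1}\otimes\dots\otimes L_b\otimes\dots\otimes\F^{U_a}.
\]
Extending a basis of each $L_b$ to a basis of $\F^{U_b}$ shows that the intersection of these spaces is $L_1\otimes\dots\otimes L_a$. So the error equals $\sum_{i\in E_1\times\dots\times E_a}u_1(i_1)\cdots u_a(i_a)Z(i)$ for some coefficients $Z(i)$. Doing this in every coordinate gives a table $Z$ supported on $E_1\times\dots\times E_a$. Take $W''=W+Z$.
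\end{proof}

A call is \emph{bad for $X$} if some $X(i)$ is not in $S_j$, or if $\gamma$ is false of $W$. Merlin \emph{wins} the call if Arthur does not reject and all output claims are true of $X$. Put $\tau=(3d\Delta+2d+1)/|\F|+e^{-g}$.

\begin{lemma}\label{lem:treesound}
Let the system be unambiguous. Consider a call whose recursion tree has $K$ calls, and any table $X$ fixed when the call begins. If the call is bad for $X$, Merlin wins with probability at most $K\tau$.
\end{lemma}
\begin{proof}
The shape of the recursion tree depends only on $j$ and the side lengths, so we may use induction on $K$. Fix the checksum. Let $W'$ be the near table that agrees with it, and let $W'=W$ if there is none. The table $W'$ is determined before Arthur tosses any coin in this call.

We first show that Merlin is unlikely to win with all pending claims true of $W'$. (Claims from Step~3 are evaluated on $Y_{W'}$.) There are three cases.
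\begin{itemize}
\item \emph{Some $(X(i),W'(i))$ violates a local equation.} Define $P$ using $X$ and $W'$. Then $\sum_{i\in I}P(i)$ is a nonzero multilinear form in $\eta_1,\dots,\eta_a$ and the coefficients that define $Q$. It vanishes with probability at most $(a+1)/|\F|$. By Lemma~\ref{lem:sumcheck}, except with total probability $(a+1+3a\Delta)/|\F|$, Arthur rejects or one of the two claims from Step~2 is false. If the claim about $X$ is false, Merlin loses.
\item \emph{The local equations hold, but some child in $W'$ is not in $S_{j-1}$.} The call in Step~3 is bad for $Y_{W'}$. Unless Merlin wins that call, Arthur rejects or a pending claim is false of $W'$.
\item \emph{Neither holds.} By $(*)$, all $X(i)$ lie in $S_j$ and $W'=W$. Since the call is bad, $\gamma$ is false of $W'$.
\end{itemize}

Now suppose that some pending claim is false of $W'$ and that the checks in Step~4 pass. Then $|E_b|>g^2$ for some $b$. Otherwise Lemma~\ref{lem:open} would give a near table $W''$ that agrees with the checksum and with all pending claims, and Lemma~\ref{lem:bind} would give $W''=W'$.

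Fix such a $b$. Since $|I_b|>g^2$, Step~5 is run for it. If the groups contain $e_1,e_2,\dots$ elements of $E_b$, then $I'_b$ misses $E_b$ with probability at most $\prod_t(1-e_t/g)\le e^{-g}$. If $I'_b$ meets $E_b$, then by \eqref{eq:newclaim} some coordinate of $v'-\ip z{W|_{I'}}$ is a nonzero multilinear form in $z_b$ and the vectors $c_{b'}$. It vanishes with probability at most $a/|\F|$. When it does not vanish, the recursive call is bad for $X|_{I'}$, and Merlin must win that call in order to win the present one.

The error terms sum to at most $\tau$. By induction, the two recursive calls contribute at most $(K-1)\tau$.
\end{proof}

If $x\notin S_d$, the first call is bad, and Arthur accepts with probability at most $K_d\tau=o(1)$. This proves Theorem~\ref{thm:tree}.

\section{Proof of the high-precision Goldwasser--Sipser theorem}

\subsection{Construction}

Let $A,\theta$ be as in Theorem~\ref{thm:gs}, and put $\delta=s^{-d}$ and $\nu=6s$. We first normalize the threshold. Let $B=\lfloor4^s/\theta\rfloor\le8^s$, and let
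\[
S_0=A^{-1}(1)\times\{0,\dots,B-1\},
\]
encoded as a subset of $\zo^\nu$ by padding with zeros. For large $s$,
\begin{align}
|A^{-1}(1)|\le\theta&\ \Longrightarrow\ |S_0|\le4^s,\label{eq:no}\\
|A^{-1}(1)|\ge(1+\delta)\theta&\ \Longrightarrow\ |S_0|\ge(1+\delta)(4^s-2^s)\ge2^{\delta/4}4^s.\label{eq:yes}
\end{align}

\begin{enumerate}[leftmargin=*]
\item Arthur sends independent, uniformly random $\F_2$-affine maps
\[
F_j:\zo^{\nu s}\to\zo^{2s(s-1)},\qquad G_j:\zo^{\nu s}\to\zo^\nu\qquad(1\le j\le d+1),
\]
and $F^*:\zo^\nu\to\zo^{2s+\lfloor s/8\rfloor}$. For $S\subseteq\zo^\nu$ write $T_j(S)=\{y\in S^s:F_j(y)=0\}$, and define $S_j=G_j(T_j(S_{j-1}))$.

These are the sets of a tree system with $\Delta=s$, depth $d+1$ and size $O(s^4)$. Its circuit $R_j(x,y)$ checks that $F_j(y)=0$ and $G_j(y)=x$.

\item Merlin sends $x\in\zo^\nu$. Arthur checks that $F^*(x)=0$, and the parties verify $x\in S_{d+1}$ using Theorem~\ref{thm:tree}.
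\end{enumerate}

The number of rounds is constant, and the verifier runs in time $s^C$ for an absolute constant $C$.

\subsection{Analysis}

Define the \emph{excess} of a set by $\ex(S)=\log(|S|/4^s)$. Each level multiplies the excess by $s$, up to an exponentially small error.

\begin{lemma}\label{lem:step}
Fix $S\subseteq\zo^\nu$ with $-1\le s\cdot\ex(S)\le s/2$. With probability at least $1-4\cdot2^{-s}$ over $F_j$ and $G_j$, the map $G_j$ is injective on $T_j(S)$ and
\[
\bigl|\ex(G_j(T_j(S)))-s\cdot\ex(S)\bigr|\le2\cdot2^{-s/2}.
\]
\end{lemma}
\begin{proof}
The size of $T_j(S)$ is a sum of pairwise independent indicators with mean
\[
N=|S|^s4^{-s(s-1)}=4^s2^{s\cdot\ex(S)}\in[2^{2s-1},2^{5s/2}].
\]
By Chebyshev's inequality, it lies in $(1\pm2^{-s/2})N$ except with probability $2^s/N\le2\cdot2^{-s}$. In that event $T_j(S)$ has at most $2\cdot2^{5s}$ unordered pairs, and each collides under $G_j$ with probability $2^{-6s}$. Finally, $|\log(1+y)|\le2|y|$ for $|y|\le1/2$.
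\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gs}]
In case \eqref{eq:no}, fix a superset $S'_0\supseteq S_0$ of size $4^s$. In case \eqref{eq:yes}, fix a subset $S'_0\subseteq S_0$ of size $\lceil2^{\delta/4}4^s\rceil$. Thus $\ex(S'_0)$ is $0$ or $\delta/4+O(4^{-s})$, respectively. Define $S'_j=G_j(T_j(S'_{j-1}))$. The containment between $S'_j$ and $S_j$ is preserved at every level.

The set $S'_{j-1}$ is independent of $(F_j,G_j)$, so we may apply Lemma~\ref{lem:step} for $j=1,\dots,d+1$ in turn. With probability $1-o(1)$, every $G_j$ is injective on $T_j(S'_{j-1})$ and
\[
|\ex(S'_j)-s^j\ex(S'_0)|\le2js^{j}2^{-s/2}=o(1).
\]
This estimate also supplies the hypothesis of the lemma at the next level, because $0\le s^{j}\ex(S'_0)\le s/4+o(1)$ for all $j\le d+1$. Condition on this event.

\emph{Completeness.} In case \eqref{eq:yes}, $|S_{d+1}|\ge4^s2^{s/4-1}$. The expected number of $x\in S_{d+1}$ with $F^*(x)=0$ is at least $2^{s/8-1}$. By Chebyshev's inequality such an $x$ exists with probability $1-o(1)$, and then Merlin is accepted.

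\emph{Soundness.} In case \eqref{eq:no}, each $G_j$ is injective on $T_j(S_{j-1})\subseteq T_j(S'_{j-1})$, so the tree system is unambiguous. Also $|S_{d+1}|\le2\cdot4^s$, so with probability $1-o(1)$ no $x\in S_{d+1}$ has $F^*(x)=0$. By Theorem~\ref{thm:tree}, Merlin is accepted with probability at most $1/10+o(1)$.
\end{proof}

\part{Extractors}\label{part:ext}

\section{Reducing the error to negligible}

The next theorem turns a short string of nearly full min-entropy into an output with negligible error. The string may depend arbitrarily on the source, as long as the two are jointly samplable.

\begin{theorem}\label{thm:amp}
Assume $\HAM$. For every integer $c\ge1$ there is an integer $D$ with the following property. Let $m=m(n)\le n$ be computable in time $\poly(n)$, with $m=\omega(\log n)$, and put $\kappa=26m$. There are a $\poly(n)$-time function $\Amp:\zo^{D\kappa}\times\zo^n\to\zo^m$ and a negligible $\eps(n)$ such that every pair $(\W,\X)\in\cC_{n^c}$ with
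\[
\minH(\W)\ge D\kappa-m\qquad\text{and}\qquad\minH(\X)\ge(D+1)\kappa
\]
satisfies $\Pr[\Amp(\W,\X)=\sigma]\le(1+\eps(n))2^{-m}$ for all $\sigma\in\zo^m$.
\end{theorem}

\subsection{Construction}

Put $q=2^\kappa$ and $\mu=2^{-m}$, and note that $\mu$ is negligible. The constant $D$ is chosen in Section~\ref{sec:rec}. Throughout, $n$ is sufficiently large.

\begin{itemize}[leftmargin=*]
\item \textbf{Hard function.} Let $f,\beta$ be given by $\HAM$, and let $\ell=D\lceil\log n\rceil$. Identify $\zo^\ell$ with $H^D$, where $H$ consists of the first $2^{\lceil\log n\rceil}\le2n$ elements of $\F_q$. Let $\widehat f:\F_q^D\to\F_q$ interpolate $f$ on $H^D$ with individual degree less than $|H|$. It has total degree at most $2Dn$, and it is computable in time $\poly(n)$ because $f\in\sfE$.

\item \textbf{Hash family.} Split the bits of $a\in\F_q$ into two elements $a_1,a_2\in\F_{2^{13m}}$. For $x\in\zo^n$, let $\Hash_a(x)$ be the first $m$ bits of $a_2\sum_{i=1}^{n}x_ia_1^{i-1}$.
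\end{itemize}
Define
\[
\boxed{\Amp(w,x)=\Hash_{\widehat f(w)}(x).}
\]

\subsection{Analysis of the construction}

\subsubsection{Preparations}

Let $\eps(n)$ be the least nonnegative number for which the conclusion holds at length $n$, and suppose that it is not negligible. Then for some integer $d\ge1$ and infinitely many $n$, there are $(\W,\X)$ as in the theorem and $\sigma$ such that
\begin{equation}\label{eq:fail}
\Pr[\Amp(\W,\X)=\sigma]\ge(1+\delta)\mu,\qquad\text{where }\delta=n^{-d}.
\end{equation}
Fix such an $n$, large enough that $\delta\ge20\mu$. Let $\Samp,\Post$ be the circuits for $(\W,\X)$. For $w\in\F_q^D$ and $a\in\F_q$, define
\[
\pi(w)=q^D\Pr[\W=w],\qquad J(w,a)=\mu^{-1}q^D\Pr[\W=w,\ \Hash_a(\X)=\sigma].
\]
The entropy of $\W$ gives $\pi(w)\le\mu^{-1}$ and $J(w,a)\le\pi(w)/\mu\le\mu^{-2}$. For uniform $w$, we have $\E\pi(w)=1$, and \eqref{eq:fail} gives $\E J(w,\widehat f(w))\ge1+\delta$.

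\begin{lemma}[Candidate lists]\label{lem:lists}
For each $w$ there is a set $B_w\subseteq\F_q$ of size at most $2^{18m}$ such that, for all $a$,
\[
J(w,a)\le(1+\mu)\pi(w)+\mu+\mu^{-2}\cdot\mathbf 1[a\in B_w].
\]
\end{lemma}
\begin{proof}
If $\pi(w)<\mu^2$ then $J(w,a)\le\mu$, and we take $B_w=\varnothing$. Otherwise $\Y=(\X\mid\W=w)$ has min-entropy at least $\kappa-2m\ge13m$. Let $B_w$ be the set of $a$ with $\Pr[\Hash_a(\Y)=\sigma]>(1+\mu)\mu$. The inequality is then immediate, and it remains to bound $|B_w|$.

Two distinct inputs collide under a random $\Hash_a$ with probability at most $\mu+(n-1)2^{-13m}$. Two independent samples of $\Y$ are equal with probability at most $2^{-13m}$. Hence
\[
\E_a\sum_{y\in\zo^m}\bigl(\Pr[\Hash_a(\Y)=y]-\mu\bigr)^2\le n2^{-13m}.
\]
The sum exceeds $\mu^4$ for each $a\in B_w$. Thus $|B_w|\le q\cdot n2^{-13m}\mu^{-4}=n2^{17m}\le2^{18m}$.
\end{proof}

\subsubsection{The test}

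We single out the correct polynomial by one known value, as in \cite{STV01}. Curves that meet at a common point, in the spirit of \cite{SU05}, let the same value serve every input.

Choose $t^*\in\F_q\setminus\{0\}$ and $v_1,v_2\in\F_q^D$ uniformly and independently. For $z\in H^D$ define
\[
\Gamma_z(t)=(1-t/t^*)\,z+t\,v_1+t^2v_2.
\]
Then $\Gamma_z(0)=z$, and the point $w^*=\Gamma_z(t^*)$ does not depend on $z$. The \emph{correct polynomial} $p_z=\widehat f\circ\Gamma_z$ has degree at most $h=4Dn$. For $p\in\F_q[t]$ of degree at most $h$, let
\[
\Test_z(p)=\E_{t\in\F_q\setminus\{0\}}J(\Gamma_z(t),p(t)).
\]

\subsubsection{Completeness and soundness}

\begin{lemma}\label{lem:curves}
There is a choice of $t^*,v_1,v_2$ such that, for every $z\in H^D$:
\begin{enumerate}[label=(\roman*)]
\item $\Test_z(p_z)\ge1+\delta-\mu$;
\item every $p\ne p_z$ of degree at most $h$ with $p(t^*)=\widehat f(w^*)$ has $\Test_z(p)\le1+\delta/4$.
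\end{enumerate}
\end{lemma}
\begin{proof}
Fix $z$, and write $\Gamma_z(t)=z+t(v_1-z/t^*)+t^2v_2$. For each value of $t^*$, the two nonconstant coefficients are uniform and independent. So the curve $\Gamma_z$ is independent of $t^*$, and its points at nonzero $t$ are uniform and pairwise independent.

By Chebyshev's inequality, the average of a $[0,\mu^{-2}]$-valued function over these points is within $\mu$ of its mean, except with probability $\mu^{-6}/(q-1)\le\mu$. Apply this to $J(w,\widehat f(w))$ and to $\pi(w)$. Except with probability $2\mu$, item (i) holds and $\E_{t\ne0}\pi(\Gamma_z(t))\le1+\mu$.

Fix such a curve. If $p(t)\in B_{\Gamma_z(t)}$ for a $\xi$ fraction of the nonzero $t$, then Lemma~\ref{lem:lists} gives
\[
\Test_z(p)\le(1+\mu)^2+\mu+\xi\mu^{-2}\le1+4\mu+\xi\mu^{-2}.
\]
Since $\delta/4\ge5\mu$, every $p$ with $\Test_z(p)>1+\delta/4$ has $\xi\ge\mu^3$. We have $(q-1)\mu^6\ge2h\cdot2^{18m}$, so Lemma~\ref{lem:johnson} shows that there are at most $2\cdot2^{24m}$ such polynomials.

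Each of them other than $p_z$ agrees with $p_z$ in at most $h$ points. Recall that $t^*$ is independent of the curve and that $p_z(t^*)=\widehat f(w^*)$. So item (ii) fails with probability at most $2h\cdot2^{24m}/(q-1)\le\mu$.

There are at most $(2n)^D$ points $z$, and $3\mu(2n)^D<1$. A union bound finishes the proof.
\end{proof}

\subsubsection{Reconstruction and completion of the proof}\label{sec:rec}

Fix $t^*,v_1,v_2$ as in Lemma~\ref{lem:curves}. Let $A_{z,p}(t,\rho)$ be the circuit that computes $(w,x)=\Samp(\rho)$ and accepts if
\[
t\ne0,\qquad\Post(\rho)=1,\qquad w=\Gamma_z(t),\qquad\Hash_{p(t)}(x)=\sigma.
\]
It does not evaluate $\widehat f$. Its size is $n^c+O(Dn^3)$, which is at most $s=n^{c+4}$. By the definition of $J$,
\[
|A_{z,p}^{-1}(1)|=\Lambda\cdot\Test_z(p),\qquad\text{where }\Lambda=(q-1)\,|\Post^{-1}(1)|\,\mu q^{-D}.
\]
The threshold $\theta=(1+\delta/4)\Lambda$ is a ratio of two integers in $[1,2^s]$.

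Consider the following protocol, with $\Samp,\Post,t^*,v_1,v_2,\widehat f(w^*)$ and $\theta$ hardwired. On input $z\in H^D$:
\begin{enumerate}
\item Merlin sends a polynomial $p$ of degree at most $h$.
\item Arthur checks that $p(0)=1$ and $p(t^*)=\widehat f(w^*)$.
\item The parties run the protocol of Theorem~\ref{thm:gs}, with exponent $d$, on $(1^s,A_{z,p},\theta)$.
\end{enumerate}

If $f(z)=1$, Merlin sends $p_z$. By item (i),
\[
\Test_z(p_z)\ge1+\delta-\mu\ge(1+\delta/4)^2\ge(1+s^{-d})(1+\delta/4),
\]
so he is accepted with probability at least $2/3$. If $f(z)=0$, every $p$ that passes Step~2 differs from $p_z$ at $0$. Item (ii) gives $|A_{z,p}^{-1}(1)|\le\theta$, so Merlin is accepted with probability at most $1/3$.

The protocol therefore computes $f$ on $\zo^\ell$. Its number of rounds is a constant $r$ that depends on $d$. For large $n$ its size is at most $s^{C_2}$, where $C_2$ is an absolute constant. In particular, $C_2$ depends on none of $d$, $D$ and $m$. So we may fix in advance an integer $D>C_2(c+4)/\beta$, and then
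\[
s^{C_2}<n^{\beta D}\le2^{\beta\ell}.
\]
We obtain $r$-round protocols of size $2^{\beta\ell}$ for infinitely many $\ell$, contradicting $\HAM$. This proves Theorem~\ref{thm:amp}.

\section{Proofs of the main theorems}

\subsection{Multiplicative extractors}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Since $\HAM$ implies $\HNP$, Theorem~\ref{thm:source} gives $\alpha'$ and an extractor $\Ext_0$ for $\cC_{n^c}$. Choose an integer $c'$ such that $(\W,\X)\in\cC_{n^{c'}}$ whenever $\X\in\cC_{n^c}$ and $\W$ is a prefix of $\Ext_0(\X)$. Apply Theorem~\ref{thm:amp} with exponent $c'$ and $m=\lfloor n^{\gamma}\rfloor$, where $\gamma=\alpha'/2$. For large $n$, $(D+1)\kappa\le\lfloor n^{\alpha'}\rfloor\le n^\alpha$.

Let $w(x)$ be the first $D\kappa$ bits of $\Ext_0(x)$, and define $\Ext(x)=\Amp(w(x),x)$. If $\X\in\cC_{n^c}$ has min-entropy at least $n^\alpha$, then each value of $w(\X)$ has probability at most $e^{1/n}2^{-D\kappa}$. Both entropy conditions of Theorem~\ref{thm:amp} hold, and the claim follows.
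\end{proof}

\subsection{Extracting almost all the entropy}

We use the extracted bits as a seed for the same source, following Shaltiel \cite{Sha08}. We include the argument to confirm that the error stays negligible.

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
Take $\SExt$ from Theorem~\ref{thm:rrv} with $m=\lfloor k-n^\alpha\rfloor$ and $\eta=2^{-\log^2n}$, so that $t=\polylog(n)$. Choose $c'$, independent of $k$, such that conditioning any $\X\in\cC_{n^c}$ on an event $\SExt(\X,y)=\sigma$ gives a source in $\cC_{n^{c'}}$. Let $\Ext_1$ be the first $t$ bits of the extractor of Theorem~\ref{thm:mult} for $\alpha/2$ and $c'$. It is multiplicative with some negligible error $\eps_1$. Define
\[
\Ext(x)=\SExt(x,\Ext_1(x)).
\]

Fix $\X\in\cC_{n^c}$ with $\minH(\X)\ge k$. Let $P_{y,\sigma}=\Pr[\SExt(\X,y)=\sigma]$ and $\zeta=2^{-m-n^\alpha/2}$. If $P_{y,\sigma}\ge\zeta$, the conditioned source has min-entropy at least $n^\alpha/2\ge n^{\alpha/2}$, so the guarantee of $\Ext_1$ applies to it. Hence, for all $y$ and $\sigma$,
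\[
\Pr[\Ext_1(\X)=y,\ \SExt(\X,y)=\sigma]\le e^{\eps_1}2^{-t}P_{y,\sigma}+\zeta.
\]
For $T\subseteq\zo^m$, summing over all $y$ and all $\sigma\in T$ gives
\[
\Pr[\Ext(\X)\in T]\le e^{\eps_1}\bigl(\Pr[\U_m\in T]+\eta\bigr)+2^{t-n^\alpha/2}.
\]
The distance from uniform is at most $e^{\eps_1}(1+\eta)-1+2^{t-n^\alpha/2}$, which is negligible.
\end{proof}

\subsection{Hard functions and pseudorandom generators}

\begin{proof}[Proof of Theorem~\ref{thm:prg}]
(a) Take $D$ from Theorem~\ref{thm:amp} for exponent $\lceil c\rceil+1$, and put $m=\lfloor\lambda/(52(D+1))\rfloor$. Parse the first $(2D+2)\kappa\le\lambda$ input bits as $(w,x)$, with $|w|=D\kappa$ and $|x|=(D+2)\kappa$. Let $\psi$ be the first bit of $\Amp(w,x)$, where $x$ is padded with zeros.

Let $A$ be a circuit of size $n^c$, and let $b$ be a bit that $A$ outputs with probability at least $2^{-m}$. Conditioned on $A=b$, the pair $(w,x)$ satisfies the hypotheses of Theorem~\ref{thm:amp}. So $\Pr[\psi=b\mid A=b]\le(1+\eps_0)/2$ for a negligible $\eps_0$. It follows that $\Pr[\psi=A]\le1/2+\eps_0/2+2^{-m}$.

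(b) Let $\lambda'=\lfloor(\lambda/\log n)^{1/3}\log n\rfloor=\omega(\log n)$. In time $\poly(n)$ one can construct $n$ sets of size $\lambda'$, with pairwise intersections at most $\log n$, in a universe of size $O(\lambda'^2/\log n)=o(\lambda)$ \cite[Chapter~7]{Vad12}. Use them in the Nisan--Wigderson generator \cite{NW94}, with the function from (a) for length $\lambda'$ and exponent $c+3$. A size-$n^c$ distinguisher with advantage $\delta$ yields a circuit of size $n^c+O(n^3)$ that computes this function on a $1/2+\delta/n$ fraction of inputs. So $\delta$ is negligible.

(c) Let $\chi$ be the first bit of the extractor of Theorem~\ref{thm:mult} for $\alpha/2$ and $c+1$. The uniform distribution on a fiber of $A$ lies in $\cC_{n^{c+1}}$. So $\chi$ has negligible bias on every fiber of size at least $2^{n^{\alpha/2}}$. The remaining fibers have total probability at most $2^{n^{\alpha/2}-n^\alpha}$.
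\end{proof}

\end{document}
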